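\documentclass[leqno]{amsart}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem*{thm*}{Theorem}
\theoremstyle{remark}
\newtheorem{example}[subsection]{Example}
\numberwithin{equation}{subsection}

\newcommand{\CH}{{\rm CH}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\van}{{\rm van}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bU}{\mathbf{U}}

\begin{document}

\title{First coniveau notch of Calabi--Yau threefolds with an involution}
\author{Claude}
\date{Autonomous unpublished manuscript}

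\begin{abstract}
Let $X$ be any Calabi--Yau threefold with a symplectic involution that has a fixed point. We prove the generalized Hodge conjecture for the anti-invariant part of $H^3(X,\Q)$. It follows that for every finite symplectic group $G$ generated by elements of $2$-power order with fixed points, the homological motives of $X$ and of a resolution of $X/G$ agree up to motives of coniveau $\geq 1$.
\end{abstract}

\maketitle

\section*{Introduction}

A \emph{Calabi--Yau threefold} is a smooth connected projective complex threefold $X$ with $\omega_X\cong\OO_X$ and $H^1(X,\OO_X)=0$. An automorphism is \emph{symplectic} if it acts trivially on $H^0(X,\omega_X)$. Let $G$ be a finite group of symplectic automorphisms, let $Y$ be a projective resolution of $X/G$, and let $P=|G|^{-1}\sum_g\Gamma(g)$ be the average of the graphs. Quotients of this kind are a basic source of mirror pairs. A conjecture of Chatzistamatiou \cite[Conjecture~3.4]{Ch} predicts effective motives $N,N'$ with
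\begin{equation}\tag{$*$}\label{star}
X\cong (X,P)\oplus N'\otimes\Q(-1),\qquad Y\cong (X,P)\oplus N\otimes\Q(-1).
\end{equation}
He proved this for the Dwork family in every dimension, and so gave a motivic reason for Wan's mirror congruence.

In cohomology, \eqref{star} says that the non-invariant part of $H^3(X,\Q)$ is supported on a divisor. That part has Hodge types $(2,1)$ and $(1,2)$, so this is a case of Grothendieck's generalized Hodge conjecture \cite{Gr}. It asks for families of curves on $X$ with non-constant Abel--Jacobi map, whereas curves on a Calabi--Yau threefold have expected dimension zero.

For K3 surfaces the analogue of \eqref{star} is due to Voisin \cite{V2} and Huybrechts \cite{Huy}; there the cohomological part is the Lefschetz $(1,1)$-theorem. For threefolds, the earlier results that we know concern particular families. Bardelli \cite{Ba} treated certain intersections of four quadrics, and Voisin \cite{V1} treated quintics with an involution. Related examples are in \cite{Pe,Hu1,Hu2}. The recent preprints \cite{O1,O2} cover surfaces with $p_g=0$ and CM abelian varieties.

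Our first theorem needs no description of $X$. We write $N^*$ for the coniveau filtration.

\begin{thm*}
Let $X$ be a Calabi--Yau threefold and $G$ a finite group of symplectic automorphisms. Assume that $G$ is generated by elements of $2$-power order, each of which has a fixed point. Then $G$ acts trivially on $H^3(X,\Q)/N^1H^3(X,\Q)$. In other words, the generalized Hodge conjecture holds for the complement of $H^3(X,\Q)^G$ in $H^3(X,\Q)$.
\end{thm*}

The theorem applies to every symplectic involution that does not act freely, and to every simple group of symplectic automorphisms containing one. It implies $\Gr^0_NH^*(X)\cong\Gr^0_NH^*(Y)$. It also gives the whole generalized Hodge conjecture for a very general deformation of the pair $(X,G)$ (Corollary~\ref{consequences}). For motives we obtain the following.

\begin{thm*}
For $X$ and $G$ as above, \eqref{star} holds for homological motives. It holds for Chow motives if the motive of $X$ is finite-dimensional, or if $G$ is generated by involutions that come from an ambient variety as in Proposition~\ref{zeroloci}.
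\end{thm*}

We do not prove \eqref{star} for Chow motives of an arbitrary $X$. Free involutions and groups of odd order also remain open; see \S\ref{open}.

The method is as follows. As Voisin did for quintics \cite{V1}, we look for curves on invariant surfaces $\Sigma\subset X$, using anti-invariant Hodge classes in $H^2(\Sigma)$. For a very ample invariant linear system, the fixed curve of the involution makes the expected dimension of the Noether--Lefschetz loci positive. One must then show that these loci exist, and that the Abel--Jacobi map varies along them in every anti-invariant direction. In place of computations with an equation of $X$, we deduce both facts from the Ax--Schanuel theorem for the mixed Hodge structures $H^3(X-\Sigma)$. The use of Ax--Schanuel to produce Hodge loci of the expected dimension is due to Eterovi\'c--Scanlon \cite{ES} and Khelifa--Urbanik \cite{KU}; see \cite{Ga,Kh} for related results in the mixed case. The passage to Chow motives of zero loci is Voisin's spreading argument \cite{V3}.

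\section{Hodge loci and the first notch of the coniveau}

\subsection{Notation}
Varieties are defined over $\C$. Cohomology, Chow groups and motives have rational coefficients. The subspace $N^1H^i(X)$ consists of the classes that vanish on the complement of some divisor. It is a sub-Hodge structure, and $\Gr^0_NH^i(X)=H^i(X)/N^1H^i(X)$.

For a rational Hodge structure $H$ of weight $-1$ we put $J(H)=H_\C/(F^0H_\C+H)$. Let $0\to H\to E\to V\to0$ be an extension of mixed Hodge structures with $V$ pure of weight $0$, and let $\lambda\in V$ be a Hodge class. A rational lift of $\lambda$ to $E$ has an image in $E_\C/F^0$, and this image lies in the subspace $H_\C/F^0$. Its class
$$a(\lambda)\in J(H)$$
does not depend on the lift.

Let $X$ be a smooth projective threefold with $H^1(X)=0$, and let $\Sigma\subset X$ be a smooth ample surface. Then $H^1(\Sigma)=0$, and the Gysin sequence gives
\begin{equation}\label{gysin}
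0\to H^3(X)(2)\to H^3(X-\Sigma)(2)\to H^2(\Sigma)_\van(1)\to0,
\end{equation}
where $H^2(\Sigma)_\van$ is the kernel of the pushforward to $X$.

\begin{lemma}\label{countable}
Let $\Sigma$ run through all smooth ample surfaces in $X$, and $\lambda$ through all Hodge classes in $H^2(\Sigma)_\van(1)$. The images of the classes $a(\lambda)$ in $J(\Gr^0_NH^3(X)(2))$ form a countable set.
\end{lemma}

\begin{proof}
The class $\lambda$ is represented by a divisor $Z$ on $\Sigma$, and $Z$ is homologically trivial on $X$. By the description of the Abel--Jacobi map in terms of extensions \cite[\S9]{Ja}, $a(\lambda)$ is the Abel--Jacobi invariant of $Z$. A family of $1$-cycles over a smooth projective curve $T$ maps $H^1(T)$ into $N^1H^3(X)$. Hence algebraically trivial cycles have invariant zero in $J(\Gr^0_NH^3(X)(2))$. The group of $1$-cycles modulo algebraic equivalence is countable.
\end{proof}

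\subsection{Monodromy}
Let $B$ be a smooth connected quasi-projective variety. Let $\EE$ be an admissible graded-polarizable variation of mixed Hodge structure on $B$ that admits an integral structure. Its \emph{algebraic monodromy group} $\bG$ is the identity component of the Zariski closure of the monodromy. A point $b$ is \emph{Hodge generic} if the Mumford--Tate group of $E_b$ is the generic one; very general points have this property. By Andr\'e \cite[Theorem~1]{An}, $\bG$ is a normal subgroup of the derived group of the generic Mumford--Tate group.

The flat bundle of $\EE$ has a canonical algebraic structure, for which the Hodge filtration is algebraic. Fix $b\in B$ and consider the algebraic bundle of pairs $(t,\phi)$, where $t\in B$ and $\phi:E_{t,\C}\to E_{b,\C}$ is a linear isomorphism. Let $\mathcal L$ be the set of pairs in which $\phi$ is parallel transport along a path. The Zariski closure $\Omega$ of $\mathcal L$ is a torsor over $B$ under the Zariski closure of the monodromy. We use the Ax--Schanuel theorem in the following form, which builds on \cite{BCFN,Chiu,GK}.

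\begin{thm}[{\cite[Theorem~1.3]{BT}}]\label{AS}
Let $W\subset\Omega$ be an irreducible algebraic subvariety and $U$ an irreducible analytic component of $W\cap\mathcal L$. If $\dim W<\dim U+\dim\bG$, then the restriction of $\EE$ to the Zariski closure of the image of $U$ in $B$ has an algebraic monodromy group strictly smaller than $\bG$.
\end{thm}

\begin{proposition}\label{key}
Suppose that $\EE$ is an extension $0\to H\to\EE\to\VV\to0$, where $H$ is constant of weight $-1$, and $\VV$ has Hodge types $(1,-1),(0,0),(-1,1)$ and polarization $q$. Put $r=h^{-1,1}(\VV)$. Assume:
\begin{enumerate}
\item[(i)] the algebraic monodromy group of $\VV$ is $\SO(V,q)$, and $\dim V\geq5$;
\item[(ii)] the period map of $\VV$ is an immersion;
\item[(iii)] the extension of local systems does not split;
\item[(iv)] $\nu:=\dim B-r\geq1$.
\end{enumerate}
Then the classes $a(\lambda)$, for $t\in B$ and Hodge classes $\lambda\in V_t$, form an uncountable subset of $J(H)$.
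\end{proposition}

\begin{proof}
The group $\bG$ acts trivially on $H$. It is therefore an extension of $\SO(V)$ by an $\SO(V)$-stable rational subspace $\bU\subset\Hom(V,H)$. Since $V$ is absolutely irreducible, $\bU=\Hom(V,H_0)$ for a rational subspace $H_0\subset H$. If $H_0$ were zero, the monodromy representation would be semisimple, contrary to (iii). Thus $H_0\neq0$. Fix a Hodge generic point $b$.

\smallskip
\emph{Step 1. Every irreducible subvariety $Z\ni b$ of positive dimension has algebraic monodromy group $\bG$.}

Let $\bG_Z\subset\bG$ be the algebraic monodromy group on a resolution of $Z$. Because $b\in Z$, the generic Mumford--Tate groups on $Z$ and on $B$ agree. Andr\'e's theorem then shows that $\bG_Z$ is normal in $\bG$. Its image in $\SO(V)$ is connected and normal, so it is trivial or everything.

If the image were trivial, $\VV$ would have finite monodromy on the resolution of $Z$. By the theorem of the fixed part its period map would be locally constant there, contrary to (ii). So $\bG_Z$ surjects onto $\SO(V)$. Being normal, it also contains $[\bG_Z,\bU]=\bU$. Hence $\bG_Z=\bG$.

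\smallskip
\emph{Step 2. Two dimension bounds.}

Trivialize the local systems on a ball $\mathcal B$ around $b$. For $\lambda\in V_\C$ and $e\in E_\C$ put
$$
B(\lambda)=\{t\in\mathcal B:\lambda\in F^0V_t\},\qquad B(e)=\{t\in\mathcal B:e\in F^0E_t\}.
$$
By (ii) and Griffiths transversality, $V_b^{0,0}\neq0$. Choose a real vector $\lambda\neq0$ in $V_b^{0,0}$ and a lift $e\in F^0E_b$. The Hodge--Riemann relations give $q(\lambda,\lambda)\neq0$. We claim
\begin{equation}\label{bounds}
\dim_bB(\lambda)\leq\nu,\qquad\dim_bB(e)\leq\nu-1.
\end{equation}

Consider the linear map
$$
{\rm Lie}(\bG)_\C\to E_\C/F^0E_b,\qquad\xi\mapsto\xi e.
$$
We have $\mathfrak{so}(V_\C)\lambda=\lambda^\perp$, and $\lambda^\perp+F^0V_b=V_\C$ because $\lambda\in F^0V_b$ is not isotropic. So the composite to $V_\C/F^0V_b$ is surjective, of rank $r$. The subalgebra ${\rm Lie}(\bU)_\C$ maps onto the image of $H_{0,\C}$ in $H_\C/F^0$. This image is not zero, since $F^0H_\C$ contains no nonzero rational vector. Therefore the map has rank at least $r+1$.

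Let $W\subset\Omega$ be the algebraic subset of pairs $(t,\phi)$ with $\phi^{-1}(e)\in F^0E_t$. By the rank estimate, its fibre over $b$ has dimension at most $\dim\bG-r-1$ at the identity. Every component of $W$ through $(b,{\rm id})$ thus has dimension at most $\dim\bG+\nu-1$. Near this point, $W\cap\mathcal L$ is identified with $B(e)$.

Suppose that $\dim_bB(e)\geq\nu$. Then Theorem~\ref{AS} gives a subvariety through $b$, of dimension at least $\nu\geq1$, on which the monodromy drops. This contradicts Step~1, and proves the second bound.

The first bound is proved in the same way, with $\VV$ in place of $\EE$. Now the rank is $r$, the components of $W$ through $(b,{\rm id})$ have dimension at most $\dim\SO(V)+\nu$, and $\dim_bB(\lambda)\geq\nu+1$ contradicts Step~1.

\smallskip
\emph{Step 3. Passage to rational classes.}

Let $\mathcal F_V$ and $\mathcal F_E$ be the total spaces of the bundles $F^0\VV$ and $F^0\EE$ over $\mathcal B$. The trivializations define holomorphic maps
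$$
p_V:\mathcal F_V\to V_\C,\qquad p_E:\mathcal F_E\to E_\C,
$$
whose fibres are the sets $B(\cdot)$. The manifold $\mathcal F_V$ has dimension $\dim V+\nu$. By \eqref{bounds} and semicontinuity, the fibres of $p_V$ near $(b,\lambda)$ have dimension exactly $\nu$. Hence $p_V$ is open near this point. Semicontinuity also gives a neighbourhood $\mathcal N$ of $(b,e)$ in which the fibres of $p_E$ have dimension at most $\nu-1$.

The projection $\mathcal F_E\to\mathcal F_V$ is open. So the image of $\mathcal N$ in $V_\C$ contains a neighbourhood of the real vector $\lambda$. We can therefore choose $(b',e')\in\mathcal N$ such that $e'$ maps to a \emph{rational} vector $\lambda'$. This vector is a Hodge class at every point of $B(\lambda')$. As $B(\lambda')$ is defined by $r$ equations,
$$
\dim_{b'}B(\lambda')\geq\nu>\dim_{b'}B(e').
$$

Choose a rational lift $e_\Q$ of $\lambda'$ and write $e'=e_\Q+h$ with $h\in H_\C$. For $t\in B(\lambda')$ let $\tilde a(t)\in H_\C/F^0$ be the image of $e_\Q$ in $E_\C/F^0E_t$. The map $\tilde a$ is holomorphic and lifts $t\mapsto a(\lambda')$. Its fibre over $-h$ is $B(e')$. By the dimension inequality, $\tilde a$ is non-constant on some component of $B(\lambda')$ through $b'$. It takes uncountably many values there, and hence uncountably many values modulo $H$.
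\end{proof}

\section{Application: Calabi--Yau threefolds with an involution}

\subsection{}\label{setup}
Let $X$ be a Calabi--Yau threefold. Then $H^2(X,\OO_X)=0$ and $H^0(X,T_X)=H^0(X,\Omega^2_X)=0$. Let $\iota\neq1$ be a symplectic involution with a fixed point. We write $\pm$ for its eigenspaces. At a fixed point its eigenvalues are $(-1,-1,1)$, so the fixed locus is a nonempty smooth curve $C$, possibly disconnected.

Let $\rho:X\to Q=X/\iota$ be the quotient map and $A$ a very ample line bundle on $Q$. For a large integer $k$ put
$$
L=\rho^*A^{k},\qquad W^\pm=H^0(X,L)^\pm.
$$
The natural linearization of $L$ is trivial along $C$, and $W^+=H^0(Q,A^k)$ has no base points. Let $B\subset\PP(W^+)$ be the dense open set of smooth surfaces $\Sigma=\{s=0\}$. At a point of $C\cap\Sigma$ the differential $ds$ is invariant and nonzero. Hence $\Sigma$ meets $C$ transversally.

The anti-invariant part of \eqref{gysin} is an extension
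\begin{equation}\label{ext}
0\to H^3(X)^-(2)\to\widetilde\EE\to\VV\to0
\end{equation}
of admissible variations on $B$, with fibres
$$
\widetilde E=H^3(X-\Sigma)^-(2),\qquad V=H^2(\Sigma)^-_\van(1).
$$
The next three lemmas hold for all sufficiently large $k$.

\begin{lemma}\label{count}
We have $h^{-1,1}(\VV)=\dim W^-$, and
$$
\dim B-\dim W^-=\tfrac14\deg(L|_C)-1>0.
$$
\end{lemma}

\begin{proof}
The section $s$ and the holomorphic $3$-form are invariant. So adjunction gives an equivariant isomorphism $H^0(\Sigma,\omega_\Sigma)=H^0(X,L)/\C s$. All of $H^{2,0}(\Sigma)$ is vanishing cohomology, since $H^{3,1}(X)=0$. This proves the first assertion.

Let $x_1,x_2$ be the Chern roots of the normal bundle $N_C$. The holomorphic Lefschetz formula gives
\begin{align*}
\dim W^+-\dim W^-&=\int_C\frac{{\rm ch}(L)\,{\rm td}(C)}{(1+e^{-x_1})(1+e^{-x_2})}\\
&=\tfrac14\left(\deg L|_C+\tfrac12\deg T_C+\tfrac12\deg N_C\right).
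\end{align*}
The last two terms cancel because $c_1(X)=0$.
\end{proof}

The following lemma is an equivariant form of Green's infinitesimal Torelli theorem \cite{Gre}.

\begin{lemma}\label{torelli}
The period map of $\VV$ is an immersion.
\end{lemma}

\begin{proof}
Let $I_C$ be the ideal sheaf of $C$. By Serre vanishing and duality we may assume the following, independently of $\Sigma$:
\begin{enumerate}
\item[(a)] $L^j$, $T_X\otimes L^j$, $I_C\otimes L^j$, $I_C\otimes T_X\otimes L^j$ and $T_X|_C\otimes L^j$ have no higher cohomology for $j\geq1$, and $H^1(X,T_X\otimes L^{-1})=0$;
\item[(b)] $W^-\cdot H^0(X,L^2)=H^0(X,I_C\otimes L^3)$.
\end{enumerate}
To see (b), let $\mathcal F=(\rho_*\OO_X)^-$. Anti-invariant functions generate $I_C$, so $\mathcal F\otimes\rho_*\OO_X\to\rho_*I_C$ is surjective. For large $k$, multiplication is then surjective on sections of the twists by $A^k$, $A^{2k}$ and $A^{3k}$.

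The normal sequence
$$
0\to T_\Sigma\to T_X|_\Sigma\xrightarrow{ds}L|_\Sigma\to0
$$
gives boundary maps $\partial_j:H^0(\Sigma,L^{j+1})\to H^1(\Sigma,T_\Sigma\otimes L^j)$. We first show that
\begin{equation}\label{generation}
H^1(\Sigma,T_\Sigma\otimes L^2)=\partial_2\big(W^-\cdot H^0(X,L^2)\big).
\end{equation}
By (a), every class on the left is $\partial_2f$ for some $f\in H^0(X,L^3)$. Also by (a), $H^0(X,T_X\otimes L^2)$ surjects onto the sections of $T_X\otimes L^2$ over the finite reduced scheme $C\cap\Sigma$. So there is a $\xi\in H^0(X,T_X\otimes L^2)$ with $ds(\xi)=f$ on $C\cap\Sigma$. Extend $ds(\xi)$ from $\Sigma$ to a section $f_1\in H^0(X,L^3)$; then $\partial_2f_1=0$. On $C$ the section $f-f_1$ is divisible by $s$, and the quotient extends to some $u\in H^0(X,L^2)$. Now $f-f_1-su$ vanishes on $C$ and has the same image as $f$ under $\partial_2$. Thus (b) implies \eqref{generation}.

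Let $v\in W^+/\C s$ be a tangent vector of $B$, with Kodaira--Spencer class $\kappa=\partial_0v$. We have $\omega_\Sigma=L|_\Sigma$ and $\Omega^1_\Sigma=T_\Sigma\otimes L$. If the derivative of the period map kills $v$, then $w\kappa=0$ in $H^1(\Sigma,T_\Sigma\otimes L)$ for all $w\in W^-$. Serre duality pairs $H^1(\Sigma,T_\Sigma)$ with $H^1(\Sigma,T_\Sigma\otimes L^2)$, and for $u\in H^0(X,L^2)$ we get
$$
\langle\kappa,\partial_2(wu)\rangle=\langle w\kappa,\partial_1u\rangle=0.
$$
By \eqref{generation}, $\kappa=0$. Finally, $H^0(\Sigma,T_X|_\Sigma)=0$ by (a) and $H^0(X,T_X)=0$. So $\partial_0$ is injective and $v=0$.
\end{proof}

\begin{lemma}\label{monodromy}
The algebraic monodromy group of $\VV$ is $\SO(V)$. Every monodromy-invariant linear form on $\widetilde E$ is zero.
\end{lemma}

\begin{proof}
For $k\geq5$ the space $W^+$ surjects onto the invariant $2$-jets along any two distinct orbits in $X$. To be singular at a point of $X-C$ is four conditions on $s$, and the point has three parameters. To be singular at a point of $C$ is two conditions, and the point has one parameter. A degenerate Hessian, or a second singular orbit, raises the codimension by at least one. Thus the singular members of a general pencil in $\PP(W^+)$ are of two kinds:
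\begin{enumerate}
\item[(1)] surfaces with exactly two nodes $x$ and $\iota x$, outside $C$;
\item[(2)] surfaces with exactly one node, on $C$.
\end{enumerate}
The surfaces of the first kind lie on an irreducible hypersurface of $\PP(W^+)$, namely the closure of the image of a projective bundle over $X-C$. By Bertini, the base curve $\Sigma_0\cap\Sigma_\infty$ of the pencil is a transverse intersection of two smooth members.

We use Lefschetz theory as in \cite{La} and \cite[Chapters~2 and 3]{V4}. Duality identifies $H^3(X-\Sigma_0)$ with $H_3(X,\Sigma_0)$, and the residue with the boundary map $\partial$. The group $H_3(X,\Sigma_0)$ is spanned by the thimbles of the pencil. Indeed, the thimbles span the image of $H_3(X-\Sigma_\infty,\Sigma_0-\Sigma_\infty)$. The cokernel embeds in $H_1(\Sigma_\infty,\Sigma_0\cap\Sigma_\infty)$, which is zero by the hyperplane theorem.

At a node of the second kind, the equivariant Morse lemma puts the pencil in the form $x^2+y^2+z^2$, with $\iota(x,y,z)=(-x,-y,z)$. The involution preserves the real thimble and its orientation. This thimble and its vanishing cycle are therefore invariant classes. By the Picard--Lefschetz formula, the local monodromy is trivial on $\widetilde E$.

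A member of the first kind gives thimbles $\Delta,\iota\Delta$ with disjoint vanishing cycles $\delta,\iota\delta$. Put $\Delta^-=\Delta-\iota\Delta$ and $\delta^-=\partial\Delta^-$, so that $\langle\delta^-,\delta^-\rangle=-4$. The Picard--Lefschetz formula for relative cycles shows that the local monodromy acts on $\gamma\in\widetilde E$ by
$$
\gamma\mapsto\gamma+\langle\partial\gamma,\delta\rangle\Delta+\langle\partial\gamma,\iota\delta\rangle\iota\Delta
=\gamma+\tfrac12\langle\partial\gamma,\delta^-\rangle\Delta^-.
$$
In particular it sends $\Delta^-$ to $-\Delta^-$. The classes $\Delta^-$ span $\widetilde E$, so every invariant linear form is zero.

By Zariski's theorem, the local monodromies of the pencil generate the monodromy group on $B$. On $V$ this group is thus generated by the reflections in the vectors $\delta^-$. These vectors span $V$. They are conjugate up to sign, because the hypersurface of surfaces of the first kind is irreducible. In this situation the Zariski closure of the group is finite or equal to ${\rm O}(V)$, by Deligne \cite[4.4.2]{De}. It is not finite, by Lemma~\ref{torelli} and the theorem of the fixed part.
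\end{proof}

\begin{thm}\label{involution}
Let $\iota$ be a symplectic involution of a Calabi--Yau threefold $X$, and assume that $\iota$ has a fixed point. Then $H^3(X)^-\subset N^1H^3(X)$.
\end{thm}

\begin{proof}
Suppose that $H=(\Gr^0_NH^3(X))^-(2)$ is not zero. Push \eqref{ext} forward to an extension $0\to H\to\EE\to\VV\to0$. A splitting of the local systems would give a flat retraction $\EE\to H$, and hence a nonzero invariant linear form on $\widetilde E$. Lemma~\ref{monodromy} excludes this.

For large $k$ we have $\dim V\geq2\dim W^-\geq5$. Lemmas~\ref{count}, \ref{torelli} and \ref{monodromy} now give all the hypotheses of Proposition~\ref{key}. So the classes $a(\lambda)\in J(H)$ form an uncountable set. Since $H$ is a direct summand of $\Gr^0_NH^3(X)(2)$, this contradicts Lemma~\ref{countable}.
\end{proof}

\begin{thm}\label{main}
Let $X$ be a Calabi--Yau threefold. Let $G$ be a finite group of symplectic automorphisms generated by elements of $2$-power order with fixed points. Then $G$ acts trivially on $\Gr^0_NH^3(X)$.
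\end{thm}

\begin{proof}
It is enough to treat one generator $g$, of order $2^m$. We use induction on $m$, for all $X$ at once. The case $m=0$ is trivial. For $m\geq1$, the involution $\iota=g^{2^{m-1}}$ has a fixed point, so it acts trivially on $\Gr^0_NH^3(X)$ by Theorem~\ref{involution}.

Let $\widetilde X$ be the blow-up of $X$ along the fixed curve of $\iota$, and put $X'=\widetilde X/\iota$. This is a smooth projective threefold with $H^1(X',\OO_{X'})=0$. The $3$-form of $X$ vanishes to order one along the exceptional divisor, which is the ramification divisor of $\widetilde X\to X'$. It therefore descends to a nowhere vanishing form, and $X'$ is a Calabi--Yau threefold.

The automorphism $g$ induces a symplectic automorphism $g'$ of $X'$ of order $2^{m-1}$. Over a fixed point of $g$ lies a $g$-stable projective line in $\widetilde X$, so $g'$ has a fixed point. There are equivariant isomorphisms
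$$
\Gr^0_NH^3(X')=\Gr^0_NH^3(\widetilde X)^\iota=\Gr^0_NH^3(X)^\iota=\Gr^0_NH^3(X).
$$
By induction, $g'$ acts trivially on the first term.
\end{proof}

\begin{corollary}\label{consequences}
Let $X$ and $G$ be as in Theorem~\ref{main}.
\begin{enumerate}
\item[(i)] For every projective resolution $Y$ of $X/G$ there is an isomorphism of Hodge structures $\Gr^0_NH^*(X)\cong\Gr^0_NH^*(Y)$.
\item[(ii)] The generalized Hodge conjecture holds in all degrees for a very general small deformation $X_t$ of the pair $(X,G)$. Moreover, $N^1H^3(X_t)$ is the orthogonal complement of $H^3(X_t)^G$.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) The Hodge structure $\Gr^0_NH^*(X)$ lives in degrees $0$ and $3$, so $G$ acts trivially on it. Its invariant part is $\Gr^0_NH^*(Y)$; see Lemma~\ref{resolution} below.

(ii) Outside degree $3$ the conjecture follows from the Lefschetz theorems. Deformations of $X$ are unobstructed, so those of $(X,G)$ form a smooth germ with tangent space $H^1(X,T_X)^G$. Fixed points persist under deformation, and Theorem~\ref{main} applies to every $X_t$.

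It remains to show that for very general $t$, a sub-Hodge structure $H'\subset H^3(X_t)^G$ without $(3,0)$-part is zero. As $t$ is very general, $H'$ stays a sub-Hodge structure on the whole germ. It is therefore orthogonal to the $3$-form and to its first derivatives, which span $F^2H^3(X_t)^G$. Being real, it is also orthogonal to the conjugate space. Hence $H'=0$.
\end{proof}

\section{Motives and zero cycles}

\subsection{}\label{effective}
We use the conventions of \cite{Ch}; motives are effective and $\Q(-1)$ is the Lefschetz motive. Let $D$ be a divisor in a smooth projective variety $X$, with resolution $\widetilde D$. A self-correspondence of $X$ supported on $X\times D$ factors through $\widetilde D\otimes\Q(-1)$. If such a correspondence induces an automorphism of a summand of $X$, then that summand has the form $N\otimes\Q(-1)$. This holds for Chow motives and for homological motives.

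\begin{lemma}\label{resolution}
Let a finite group $G$ act faithfully on a smooth connected projective variety $X$, and let $Y$ be a projective resolution of $X/G$. Then $Y\cong(X,P)\oplus N\otimes\Q(-1)$ for some Chow motive $N$.
\end{lemma}

\begin{proof}
This is a variant of \cite[Proposition~1.4]{Ch}. Choose a smooth projective $G$-variety $X'$ with an equivariant birational morphism $f:X'\to X$ and an invariant morphism $f':X'\to Y$ over $X/G$. Put $\alpha=f'_*f^*$ and $\beta=|G|^{-1}f_*f'^*$.

The correspondence $\beta\alpha$ is supported on $X\times_{X/G}X$, which is the union of the graphs. It equals $P$ over a dense open subset of $X/G$, so $\beta\alpha=P$. Also $\alpha P=\alpha$, and therefore $\alpha\beta$ is a projector with image $(X,P)$. This projector is supported on $Y\times_{X/G}Y$ and equals the diagonal over a dense open subset of $X/G$. The complementary projector is thus supported on $Y\times D$ for a divisor $D$, and \ref{effective} applies.
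\end{proof}

\begin{lemma}\label{cycle}
Let $X$ and $G$ be as in Theorem~\ref{main}. There are a divisor $D\subset X$ and a cycle $Z$ on $D\times D$ that is homologous to $\Delta_X-P$ on $X\times X$.
\end{lemma}

\begin{proof}
The class of $\Delta_X-P$ has K\"unneth components only in bidegrees $(2,4)$, $(3,3)$ and $(4,2)$. The groups $H^2(X)$ and $H^4(X)$ are spanned by divisors and curves. This takes care of the first and last components.

The middle component is a Hodge class in $H'\otimes H'$, where $H'=(1-P)H^3(X)$. By Theorem~\ref{main}, $H'$ is supported on a divisor $D$. By mixed Hodge theory it then lies in the Gysin image of $H^1(\widetilde D)$. Polarizable Hodge structures are semisimple, so the middle component lifts to a Hodge class in $H^2(\widetilde D\times\widetilde D)$. That class is algebraic by the Lefschetz $(1,1)$-theorem.
\end{proof}

\begin{proposition}\label{zeroloci}
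Let $M$ be a smooth projective variety whose Chow motive is a sum of Tate motives. Let $\iota$ be an involution of $M$, let $\mathcal E$ be an $\iota$-linearized vector bundle of rank $\dim M-3$, and put $S=H^0(M,\mathcal E)^+$. Assume that $S\to\mathcal E_x\oplus\mathcal E_y$ is surjective whenever $x,y$ are non-fixed points in distinct orbits.

Suppose that the zero scheme $X$ of a section in $S$ is a Calabi--Yau threefold, that $\iota|_X$ is symplectic and has a fixed point, and that $H^3(X)^-\neq0$. Then $\iota$ acts trivially on $\CH_0(X_F)$ for every field $F\supset\C$.
\end{proposition}

\begin{proof}
We follow the method of \cite{V3}. Let $K=\C(S)$, and let $X_K$ be the zero scheme of the generic section. The assumptions on $X$ are preserved by deformation, so they hold for $X_{\bar K}$. Put $\epsilon=\frac12(\Delta-\Gamma(\iota))$.

Choose an isomorphism $\bar K\cong\C$ and apply Lemma~\ref{cycle} to the group generated by $\iota$. Then average the resulting cycle over its Galois conjugates. This gives a cycle $Z$ defined over $K$, supported on $D\times D$ for a divisor $D\subset X_K$, with the same class as $\epsilon$ in the $\ell$-adic cohomology of $X_{\bar K}\times X_{\bar K}$.

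Let $R\subset M\times M$ be the union of the diagonal, the graph of $\iota$, $M^\iota\times M$ and $M\times M^\iota$. The triples $(s,x,y)$ with $s\in S$, $(x,y)\notin R$ and $s(x)=s(y)=0$ form a vector bundle over $(M\times M)-R$. The generic fibre of this variety over $S$ is $(X_K\times X_K)-R$. Hence the Chow groups of $(X_K\times X_K)-R$ are generated by restrictions of classes on $M\times M$. These classes are sums of external products, since $M$ has a Tate motive.

By localization, $Z$ is a linear combination of external products, $\Delta$, $\Gamma(\iota)$, and cycles supported on $X_K^\iota\times X_K$ or $X_K\times X_K^\iota$. Composition with $\epsilon$ on both sides kills the cycles of the last kind. Therefore
$$
\epsilon\circ Z\circ\epsilon=c\,\epsilon+\sum_i\alpha_i\times\beta_i
$$
with $c\in\Q$ and anti-invariant cycles $\alpha_i,\beta_i$. External products of cycles act as zero on $H^3$. As $H^3(X_{\bar K})^-\neq0$, we find $c=1$.

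A nonzero anti-invariant cycle has positive codimension. So $\epsilon$ is rationally equivalent to a cycle on $D'\times X_K$ for a divisor $D'$. This property passes to $X$ by specialization \cite[\S20.3]{Fu}. By the moving lemma, $\epsilon$ then acts as zero on $\CH_0(X_F)$.
\end{proof}

\begin{example}
Let $\iota(x:y)=(-x:y)$ be a linear involution of projective space, where $x$ and $y$ are groups of coordinates. The invariant quadrics separate the orbits. Multiplying them by suitable eigenforms shows that, in each degree $d\geq3$, both eigenspaces separate the non-fixed orbits. The surjectivity assumption therefore holds for every invariant complete intersection, as long as none of its equations is a quadric $\sum a_{ij}x_iy_j$. This includes the quintics of \cite{V1}.
\end{example}

\begin{thm}\label{motives}
Let $X$ and $G$ be as in Theorem~\ref{main}, and let $Y$ be a projective resolution of $X/G$. Then \eqref{star} holds for homological motives. It holds for Chow motives in each of the following cases:
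\begin{enumerate}
\item[(i)] the motive of $X$ is finite-dimensional in the sense of Kimura;
\item[(ii)] $G$ is generated by involutions, each of which arises as in Proposition~\ref{zeroloci}.
\end{enumerate}
\end{thm}

\begin{proof}
The assertion about $Y$ is Lemma~\ref{resolution}. Put $P'=\Delta_X-P$ and take $Z$ from Lemma~\ref{cycle}. The endomorphism $P'ZP'$ of $(X,P')$ is homologous to the identity. By \ref{effective}, the homological motive $(X,P')$ has the form $N'\otimes\Q(-1)$.

In case (i), homologically trivial endomorphisms of $(X,P')$ are nilpotent \cite{Ki}. Then $P'ZP'$ is an automorphism of the Chow motive, and \ref{effective} applies again.

In case (ii), $G$ acts trivially on $\CH_0(X_F)$ for every field $F\supset\C$. So $(X,P')$ has no zero cycles over any extension of $\C$. Such a motive has the form $N'\otimes\Q(-1)$ by \cite[Proposition~1.2]{Ch}.
\end{proof}

\section{Open cases}\label{open}

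\subsection{}
The fixed point is needed for Lemma~\ref{count}. For a free involution we have $\dim W^+=\dim W^-$, and the Noether--Lefschetz loci have expected dimension $-1$. For an automorphism of prime order $p\geq3$, a rational non-invariant class has to satisfy the conditions of all $p-1$ nontrivial characters. Their number is asymptotic to $(p-1)\dim B$. So these loci do not reach, for example, the quintics with a free action of a group of order $5$.

\subsection{}
For an arbitrary $X$, Lemma~\ref{cycle} gives only a homological identity between $\Delta_X-P$ and $Z$. Chatzistamatiou's conjecture for the groups of Theorem~\ref{main} would follow from the nilpotence of the single homologically trivial correspondence $P'-P'ZP'$.

\end{document}
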